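\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bra}[1]{\langle#1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
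\newtheorem{assumption}[theorem]{Assumptions}
\numberwithin{equation}{section}

\begin{document}

\title[Metastable transition times for an isolated string]{Sharp asymptotics of metastable transition times for a string without friction or noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a nonlinear Klein--Gordon equation on the line, started from the thermal state of a metastable well at temperature $\e$. The dynamics is Hamiltonian, and only the initial condition is random. The potential is harmonic near the bottom of the well and satisfies a dispersion hypothesis, which we verify for an explicit family. We prove that, over times exponentially long in $1/\e$, the transitions obey a Poisson law whose intensity is given by Eyring's formula, prefactor included. The lifetime of a long string is therefore asymptotically exponential. For an explicit range of potentials we reach the thermodynamic limit and obtain the Kolmogorov--Johnson--Mehl law. On a circle of fixed length, even the Arrhenius law fails.
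\end{abstract}

\subjclass[2020]{82C05; 35L71, 35R60, 60G70}
\keywords{Metastability, Eyring--Kramers formula, transition state theory, nonlinear wave equation, random initial data, nucleation}

\maketitle

\section{Introduction}

A metastable system leaves its state after a long and unpredictable delay. Eyring \cite{Ey} computed the rate of this event in Hamiltonian mechanics, as the equilibrium flux through a saddle point. His argument presupposes that trajectories cross the saddle only once, and that the system keeps no memory of the time already spent in the well. Kramers \cite{Kr} secured the loss of memory by adding friction and noise, and the rigorous theory has grown mostly around Markovian models of this kind.

Here we return to Eyring's setting. We consider an infinite elastic string in a potential $V$, isolated from any environment:
\begin{equation}\label{eq:nlw}
\partial_{tt}u=\partial_{xx}u-V'(u),\qquad (x,t)\in\R\times\R^+ .
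\end{equation}
The potential equals $u^2/2$ on an interval $[-a,a]$, which may be arbitrarily small, and becomes negative farther out. Thus $u=0$ is metastable. At time $0$ the string is in the Gibbs state of the harmonic well at temperature $\e$. Afterwards it moves deterministically. To leave the well it must form a \emph{critical droplet}, that is, pass near a translate of $\pm Q$, where $Q$ is a localized stationary solution of energy $E$.

Our aim is to find the law of this event. Theorem \ref{th:main} states that, for a space-time region $\cD$ which contains the past of each of its points,
\begin{equation}\label{eq:intro}
\bP[\text{no transition in }\cD]=e^{-\Gamma_\e|\cD|}+o(1),\qquad
\Gamma_\e=2\,\frac{\lambda}{2\pi}\sqrt{\frac{E}{2\pi\e}}\;\frac{e^{-E/\e}}{\sqrt{|\mathrm{Det}'|}} .
\end{equation}
Here $-\lambda^2$ is the negative eigenvalue of the Hessian at $Q$, and $\mathrm{Det}'$ is the ratio of the determinants of the Hessians at $Q$ and at $0$, with the zero mode removed. The factor $2$ counts the two signs. This is Eyring's rate in the form given for fields by Langer \cite{La} and Affleck \cite{Af}. The duration of $\cD$ may be as large as $e^{\kappa/\e}$, for any $\kappa<2a^2/3$. If $E<4a^2/3$, this covers the whole decay of the infinite string.

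\bigskip

For noisy dynamics such formulas are well established. Bovier, Eckhoff, Gayrard and Klein \cite{BEGK} treated reversible diffusions. For the overdamped string on a bounded interval, Faris and Jona-Lasinio \cite{FJ} found the exponent, and Barret \cite{Ba} and Berglund and Gentz \cite{BG} found the prefactor. The article \cite{Ba} is the starting point of the present work. Later results include the two dimensional Allen--Cahn equation \cite{BDW} and abstract gradient systems \cite{BD}. All of them concern Markov processes driven by noise.

For wave equations without noise, the known results concern the \emph{mean frequency} of transitions in equilibrium. Newhall and Vanden-Eijnden \cite{NV} computed the frequency of crossings of a dividing surface on a bounded interval. Barashkov and Laarne \cite{BL} extended this to small tori of dimension two and three, and showed in dimension two that almost all crossings are true transitions. A mean frequency does not determine how long a typical trajectory waits, since a few trajectories could account for all the transitions. For our potentials, typical lifetimes on a fixed circle are in fact far longer than the Arrhenius time (Proposition \ref{prop:short}).

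The question is also debated in physics. In simulations of \eqref{eq:nlw} with a quartic potential, P\^irvu, Shkerin and Sibiryakov \cite{PSS} found rates below \eqref{eq:intro} and survival curves which are not exponential. They argued, from Liouville's theorem and time reversal, that the rate \eqref{eq:intro} is recovered as $\e\to0$ at times short compared with the lifetime; see also \cite{GHSS}. Large deviation principles for extreme waves in dispersive equations with random data are proved in \cite{GGKS,BGMS,BDG}, on time scales polynomial in the amplitude. We know of no earlier proof of an exponential or Poisson law for the metastable transitions of an isolated nonlinear field.

\bigskip

The main difficulty is that \eqref{eq:nlw} has no renewal structure. The field leaves the harmonic range at exponentially many places before a transition occurs, and each of these failed attempts emits waves which are never damped. We show that the attempts are sparse, that each one has a nearly deterministic shape, and that their total radiation is too weak to change the outcome of any of them. The loss of memory then comes from the dispersion of the linear equation.

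Several ingredients are borrowed. The flux computation follows transition state theory \cite{Ey,NV,BL}, and our lower bound makes the time reversal argument of \cite{PSS} rigorous. To verify our hypothesis on examples we use the scattering theorem of Ibrahim, Masmoudi and Nakanishi \cite{IMN}, and adapt the one-pass argument of Nakanishi and Schlag \cite{NS,KNS}. The last step is modelled on the Poisson limit for exceedances of Gaussian processes \cite{LLR}.

The exact harmonicity near $0$ is essential to the proof, so the quartic potential is not covered. We prove convergence in law of the lifetimes, and make no claim about their expectations.

\bigskip

Section \ref{sec:results} contains the assumptions, the results and a sketch of the proof. Section \ref{sec:det} deals with solutions of finite energy, and Section \ref{sec:gauss} with the Gaussian initial condition. In Section \ref{sec:block} we compute the transition probability in a small space-time block. Section \ref{sec:global} assembles the blocks.

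We write $z=(x,t)$, $|z|=\max(|x|,|t|)$ and $\Pi=\{t\ge0\}$. The closed ball for this norm is $B(z,R)$, and $Z^R$ is the closed $R$-neighborhood of a set $Z$. A \emph{cell} is a closed unit square with integer vertices. The scalar product and norm of $L^2(\R)$ are $\bra{\cdot,\cdot}$ and $\norm\cdot$. For a function $\chi$ on $\R$ we put $\chi_y=\chi(\cdot-y)$. Constants $c,C>0$ do not depend on $\e$.

\section{Results}\label{sec:results}

\subsection{The equation}

\begin{assumption}\label{hyp:V}
We have $V(u)=u^2/2-F(u)$, where:
\begin{itemize}
\item $F$ is even, nonnegative and $C^4$;
\item $F=0$ on $[-a,a]$ for some $a>0$;
\item $V$ has a smallest positive zero $b$, and $V'(b)<0$.
\end{itemize}
\end{assumption}

We put $g=F'$. On $\cH=H^1(\R)\times L^2(\R)$ the energy is
\[
H(u,v)=H_0(u,v)-\int F(u),\qquad H_0(u,v)=\frac12\int (v^2+u'^2+u^2)\ \ge\norm u_\infty^2 .
\]
A \emph{free wave} is a solution of $\partial_{tt}h=\partial_{xx}h-h$. The thermal field $\phi$ is the centered stationary Gaussian free wave on $\R^2$ with covariance $\e\,\cC(z-z')$, where
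\[
\cC(x,t)=\frac1{2\pi}\int_\R\frac{\cos(kx)\cos(t\sqrt{1+k^2})}{1+k^2}\,dk .
\]
Its Cauchy data are an Ornstein--Uhlenbeck process and an independent white noise, with formal density $e^{-H_0/\e}$. We have
\begin{equation}\label{eq:cov}
\cC(0)=\tfrac12,\qquad \cC(0)-\cC(z)\le C|z|,\qquad |\cC(z)|\le C(1+|z|)^{-1/2}.
\end{equation}
For the last bound, note that $\cC=e^{-|x|}/2$ when $|t|\le|x|$. Otherwise van der Corput's lemma bounds the contribution of $|k|\sim2^j$ by $C2^{-j/2}|t|^{-1/2}$.

The free waves of finite energy, with squared norm $2H_0$, form the Hilbert space with reproducing kernel $\cC$. In particular they vanish at infinity in $\R^2$, and their weak convergence implies locally uniform convergence.

We follow the string until $|u|$ reaches a level $b_*>b$, fixed below. By finite speed of propagation, the events we study do not depend on $F$ outside $[-b_*,b_*]$. So, once $b_*$ is chosen, we modify $F$ outside $[-b_*-1,b_*+1]$ to make its support compact. Then $g$ is bounded and Lipschitz.

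Let $G(x,t)=\frac12J_0(\sqrt{t^2-x^2})\one_{t>|x|}$ be the retarded fundamental solution. For a continuous $f$ and a set $N\subset\R^2$ bounded below in time, let $u[f,N]$ be the unique continuous solution of
\[
u=f+G*(\one_N\,g(u)).
\]
Its \emph{nonlinear set} is $\{z\in N:|u(z)|>a\}$. The solution of \eqref{eq:nlw} with thermal initial condition is $u=u[\phi,\Pi]$. Since $|G|\le\frac12$, Gronwall's lemma gives
\begin{equation}\label{eq:lip}
\sup_N|u[f,N]-u[f',N]|\le e^{C|N|}\sup_N|f-f'| .
\end{equation}
Since $|J_0(s)|\le Cs^{-1/2}$, we also have, for $R\ge1$,
\begin{equation}\label{eq:G}
\int_{B(z,R)}|G|\le CR^3\,\bar G(z),\qquad
\bar G(z)=(1+|t-x|)^{-\frac14}(1+|t+x|)^{-\frac14}\le(1+|z|)^{-\frac14}.
\end{equation}

\subsection{Stationary points}

The nonzero stationary solutions in $H^1$ are the \emph{saddles} $\pm Q_y$, $y\in\R$. Here $Q$ is even and positive, with $Q(0)=b$ and $Q'^2=2V(Q)$. For large $|x|$ we have $Q(x)=c_Qe^{-|x|}$. The energy of the saddles is
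\[
E=\norm{Q'}^2=2\int_0^b\sqrt{2V}\in(a^2,b^2).
\]
By Sturm's theory the Hessian $\cA=-\partial_{xx}+V''(Q)$ has exactly one negative eigenvalue $-\lambda^2$, with a positive normalized eigenfunction $\psi$. Its kernel is spanned by $\psi^0=Q'/\sqrt E$. The rest of its spectrum is positive and bounded away from $0$.

By the unstable manifold theorem \cite{BJ}, there are two solutions of \eqref{eq:nlw} such that
\[
U_\pm(t)=Q\pm e^{\lambda t}\psi+o(e^{\lambda t})\quad\text{in }H^1,\text{ as }t\to-\infty .
\]
Moreover, any nonstationary solution whose Cauchy data converge exponentially fast to $(Q,0)$ in $\cH$ as $t\to-\infty$ is a time translate of $U_+$ or $U_-$. For very negative $t$ we have $\norm{U_-(t)}_\infty<b<\norm{U_+(t)}_\infty$. Thus $U_-$ is the collapsing droplet and $U_+$ the growing one. Let $b_+=\sup|U_+|\in(b,\infty]$ be the height reached by the latter. We fix any level $b_*\in(b,b_+)$; this inequality survives the modification of $F$ made above.

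The \emph{well} is the set
\[
\cW=\{(u,v)\in\cH:\ H(u,v)\le E,\ \norm u_\infty<b\}.
\]
It is invariant under the flow (Lemma \ref{lem:well}).

\begin{assumption}\label{hyp:disp}
For every solution $U$ in $\cW$, the norm $\norm{U(t)}_\infty$ tends to $0$ or to $b$ as $t\to+\infty$. For $U=U_-$ the limit is $0$.
\end{assumption}

In words, the well contains no breather and no homoclinic orbit. The hypothesis involves only deterministic solutions of finite energy.

\begin{proposition}\label{prop:ex}
Let $F(u)=\mu(|u|-a)_+^\gamma$ with $a,\mu>0$ and $\gamma>6$. Then Assumptions \ref{hyp:V} and \ref{hyp:disp} hold, and $b_+=\infty$. Moreover $E<4a^2/3$ when $\mu$ is large enough.
\end{proposition}

Since only $V$ on $[-b_*,b_*]$ matters, this also provides examples of confining potentials with several wells.

\subsection{Main results}

Assumptions \ref{hyp:V} and \ref{hyp:disp} are in force from now on. We shall see that $\mathrm{Det}'=-E/(2c_Q^2)$, so the rate in \eqref{eq:intro} is
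\begin{equation}\label{eq:Gamma}
\Gamma=\Gamma_\e=\frac{\lambda\,c_Q}{\pi^{3/2}\sqrt\e}\;e^{-E/\e}.
\end{equation}

\begin{theorem}\label{th:main}
For each $\e$, let $T_\e\ge0$ be a $1$-Lipschitz function on a compact interval $J_\e$, vanishing at its endpoints. Put $\cD_\e=\{(x,t):x\in J_\e,\ 0\le t\le T_\e(x)\}$. Suppose that, as $\e\to0$,
\[
\limsup\,\e\ln\max T_\e<\tfrac23a^2,\qquad \limsup\,\e\ln|J_\e|<E,\qquad \Gamma_\e|\cD_\e|\to\theta\in[0,\infty).
\]
Then
\[
\lim_{\e\to0}\bP\Big[\sup_{\cD_\e}|u|<b_*\Big]=e^{-\theta}.
\]
\end{theorem}

For a compact set $X\subset\R$, the lifetime $\tau_\e(X)$ is the first time $t$ at which the backward light cone of $X\times\{t\}$ contains a point of $\Pi$ where $|u|\ge b_*$.

\begin{corollary}\label{cor:exp}
Let $0<\kappa<\min(2a^2/3,E/2)$ and $\e\ln L_\e\to E-\kappa$. Then $\Gamma_\e L_\e\,\tau_\e([0,L_\e])$ converges in law to an exponential variable of mean one.
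\end{corollary}

\begin{corollary}\label{cor:kjm}
Suppose that $E<4a^2/3$. Let $(x_i,t_i)$ be a Poisson process of unit intensity on $\Pi$. Then
\[
\sqrt{\Gamma_\e}\;\tau_\e\big(\{x/\sqrt{\Gamma_\e}\}\big)\longrightarrow\min_i\,(t_i+|x-x_i|)
\]
in law, as processes in $x$, for the topology of locally uniform convergence. In particular $\bP[\sqrt{\Gamma_\e}\,\tau_\e(\{0\})>t]\to e^{-t^2}$.
\end{corollary}

In contrast with the noisy string of \cite{Ba}, a large volume is necessary.

\begin{proposition}\label{prop:short}
Consider \eqref{eq:nlw} on a circle of fixed length, with Gaussian data of formal density $e^{-H_0/\e}$. There is $c>0$ such that, with probability tending to one, $|u|<a$ up to time $\exp(\exp(c/\sqrt\e))$.
\end{proposition}

\subsection{Sketch of proof of Theorem \ref{th:main}}

We fix $\bar b\in(b_*,b_+)$ and use the scales
\[
\Lambda_0=|\ln\e|^2,\qquad\Lambda=|\ln\e|^{30},\qquad\ell=\lceil|\ln\e|^{40}\rceil,\qquad\rho=\exp(\e^{-1/4}).
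\]
The point of this choice is that $e^{C\ell^2}=\rho^{o(1)}$, while $\rho=e^{o(1/\sqrt\e)}$. The proof has four steps.
\begin{enumerate}
\item In every relevant square of side $\rho^2$, the field $\phi$ is within $\e^{1/4}$ of a free wave of energy at most $E+o(1)$ (Lemma \ref{lem:borell}).
\item Such a wave either causes a few brief nonlinear events, or spends all its energy on approaching one saddle (Lemma \ref{lem:dich}).
\item With the nonlinearity switched on in a single block, the probability of a transition is $\Gamma$ per unit area (Proposition \ref{prop:block}).
\item Distant nonlinear events perturb each other by at most $\rho^{-1/5}$, which is negligible even after amplification by \eqref{eq:lip}. Distant blocks are asymptotically independent (Section \ref{sec:global}).
\end{enumerate}

Many claims below hold for small $\e$, uniformly over a set of configurations. To prove one, we take any sequence $\e\to0$ and any sequence of such configurations, and check the claim along a subsequence. We usually omit the index of the sequence.

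\section{Solutions of finite energy}\label{sec:det}

\subsection{The well}

For $|s|\le b$ put $W(s)=\int_0^{|s|}\sqrt{2V}$. If $\norm u_\infty\le b$, then
\begin{equation}\label{eq:bog}
\int_{x_1}^{x_2}\Big(\frac{u'^2}2+V(u)\Big)\ge|W(u(x_1))-W(u(x_2))| .
\end{equation}
In particular $H(u,0)\ge E$ when $\norm u_\infty=b$. Also $E-2W(b-d)\le Cd^{3/2}$. The next lemma uses only Assumptions \ref{hyp:V}.

\begin{lemma}\label{lem:well}
If $(u_n,v_n)\in\cW$ and $u_n(0)=\norm{u_n}_\infty\to b$, then $(u_n,v_n)\to(Q,0)$ in $\cH$. The set $\cW$ is bounded, and is invariant in both directions of time.
\end{lemma}

\begin{proof}
Write $u_n(0)=b-d$ and $\eta=u_n'+\sgn(x)W'(u_n)$. Completing the square,
\[
H(u_n,v_n)=2W(b-d)+\tfrac12\norm{v_n}^2+\tfrac12\norm\eta^2 ,
\]
so $\norm{v_n}+\norm\eta\le Cd^{3/4}$. Let $Y$ be the inverse of $Q$ on $\R^+$. For $x>0$ we have $Y(u_n)'=1-\eta/W'(u_n)$ as long as $u_n>0$. For fixed $\delta>0$, we have $W'(u_n)\ge c_\delta\sqrt d$ as long as $u_n\ge\delta$, so the last term is $O(d^{1/4})$ in $L^2$. Since $Y(u_n(0))\to0$, and the case $x<0$ is symmetric, $u_n\to Q$ locally uniformly. Hence $u_n\to Q$ in $H^1_{\rm loc}$.

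The energy outside a large interval is therefore small. By \eqref{eq:bog}, $|u_n|\le a$ there, so the $H^1$ norm is small there too. This proves the convergence. Boundedness follows, because $V(s)\ge c_\delta s^2$ for $|s|\le b-\delta$. Finally, a solution leaving $\cW$ would be equal to a saddle at its exit time, and so would be stationary.
\end{proof}

\subsection{A dichotomy}

\begin{lemma}\label{lem:dich}
Let $N_n\subset\Pi$ be bounded sets, $f_n$ continuous functions and $h_n$ free waves, with $\limsup H_0(h_n)\le E$ and $\sup_{N_n}|f_n-h_n|\to0$. Let $0<a'<a$ and $Z_n=\{z\in N_n:|f_n(z)|\ge a'\}$. Suppose that $\dist(Z_n,\Pi\setminus N_n)\to\infty$. Put $u_n=u[f_n,N_n]$. Along a subsequence, one of the following holds.
\begin{enumerate}
\item[(a)] We have $\limsup\sup_{N_n}|u_n|<b$, and the nonlinear set of $u_n$ lies in $Z_n^R$ for a fixed $R$.
\item[(b)] There are $z_n=(x_n,t_n)\in Z_n$ such that $h_n(z_n+\cdot)$ converges in energy to a free wave $h$ with $H_0(h)=E$. If $t_n\to\infty$, the solution $U$ of \eqref{eq:nlw} which equals $h$ for very negative times lies in $\cW$, and $\norm{U(t)}_\infty\to b$ as $t\to+\infty$.
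\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $Z_n$ contains $k$ points at mutual distance at least $R$. The reproducing property and \eqref{eq:cov} give, for large $n$,
\[
(ka'/2)^2\le2H_0(h_n)\,(k/2+Ck^2R^{-1/2}).
\]
For large $R$ this bounds $k$. So, along a subsequence, $Z_n$ stays within a bounded distance of points $z_n^1,\dots,z_n^k\in Z_n$ whose mutual distances diverge. We may assume that $h_n(z_n^j+\cdot)$ converges weakly to a free wave $h^j$, and that the time coordinate of $z^j_n$ converges to $\tau^j\in[0,\infty]$.

Let $U^j=h^j+G*(\one_{t\ge-\tau^j}\,g(U^j))$, with $U^j=h^j$ for very negative times. For $t\ge-\tau^j$ this is a solution in $\cW$, because $H\le H_0$ and $\norm{h^j}_\infty^2\le E<b^2$. If $\norm{U^j(t)}_\infty\to b$ for some $j$, then $E=H(U^j)\le H_0(h^j)$ by Lemma \ref{lem:well}. The convergence to $h^j$ is then strong, and (b) holds.

Otherwise, by Assumptions \ref{hyp:disp}, every $U^j$ has a bounded nonlinear set. Choose $R$ so large that these sets lie in $B(0,R)$, that the sets $B^j_n=B(z_n^j,R)\cap\Pi$ cover $Z_n$, and that $|U^j-h^j|\le(a-a')/2k$ outside $B(0,R)$. The last requirement can be met by \eqref{eq:G}.

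Let $\wh u_n=u[f_n,\bigcup_jB^j_n]$. The influence of one of these sets on another tends to $0$ by \eqref{eq:G}. So by \eqref{eq:lip}, $\wh u_n-U^j(\cdot-z_n^j)\to0$ uniformly on $B_n^j$. The corresponding sources converge in $L^1$. Therefore $|\wh u_n|\le a'+(a-a')/2+o(1)<a$ on the rest of $N_n$. Thus $\wh u_n=u_n$, and (a) holds.
\end{proof}

In case (b), $h_n\to0$ uniformly outside $B(z_n,R_n)$ whenever $R_n\to\infty$. So an approach to a saddle leaves no energy for any other event nearby.

\subsection{Proof of Proposition \ref{prop:ex}}

In this subsection $F$ is not truncated. Let $\vartheta=u\,d/du$. For $u>a$ we have $\vartheta(u-a)^k=k(u-a)^k+ka(u-a)^{k-1}$. Hence, for $6<\gamma'\le\gamma$,
\begin{equation}\label{eq:conv}
(\vartheta-\gamma')F\ge0,\qquad(\vartheta-2)(\vartheta-\gamma')F\ge0,
\end{equation}
with strict inequalities for $|u|>a$. In particular $bF'(b)\ge\gamma b^2/2$, so $V'(b)<0$. As $\mu\to\infty$ we have $b\to a$, so eventually $E<b^2<4a^2/3$.

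\smallskip\emph{Step 1: the virial functional.} Put $\cK(u)=\norm{u'}^2-\frac12\int(\vartheta-2)F(u)$. We claim that
\begin{equation}\label{eq:K}
\cK(u)\ge c\,\norm{u'}^2\,(b-\norm u_\infty)\qquad\text{on }\cW .
\end{equation}
Let $u\neq0$, $u^s=e^{s/2}u(e^s\cdot)$ and $N(s)=\int F(u^s)$. Then $\cK(u)=\norm{u'}^2-N'(0)$. By \eqref{eq:conv}, $N''\ge\beta N'$ with $\beta=(\gamma-2)/2>2$. At $s_1=2\ln(b/\norm u_\infty)$ we have $H(u^{s_1},0)\ge E\ge H(u,0)$. Hence
\[
N'(0)\int_0^{s_1}e^{\beta s}ds\le\norm{u'}^2\int_0^{s_1}e^{2s}ds .
\]
This gives $\cK(u)\ge c\norm{u'}^2\min(s_1,1)$, and \eqref{eq:K} follows.

\smallskip\emph{Step 2: solutions which avoid the saddles.} We use the following case of \cite[Theorem 1.1 and Proposition 1.2]{IMN}. Let $F$ be even, $C^2$ and zero near $0$, and satisfy \eqref{eq:conv} for some $\gamma'>6$. Consider a solution with $\cK(U(0))\ge0$ whose energy is below the least energy of a nonzero stationary solution. Then it is asymptotic in $\cH$ to a free wave as $t\to\infty$.

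Let $U$ be a solution in $\cW$ with $|U|\le b-\delta$ for $t\ge0$, where $0<\delta<b-a$. Subtract from $F$ a small even bump supported in $b-\delta<|u|<b$. This preserves \eqref{eq:conv}, does not affect $U$ for $t\ge0$, and increases $E$ strictly. The quoted theorem then gives $\norm{U(t)}_\infty\to0$.

\smallskip\emph{Step 3: no return.} To obtain Assumptions \ref{hyp:disp}, it remains to exclude a solution $U$ in $\cW$ with the following property. There is $\delta>0$ such that, for every small $d$, there are times $t_1<t_0<t_2$ with $\norm{U(t_0)}_\infty\le b-\delta$, and with $\norm{U(t)}_\infty\le b-d$ on $[t_1,t_2]$, equality holding at both ends.

By Lemma \ref{lem:well} and the continuity of the flow, $t_0-t_1$ and $t_2-t_0$ diverge as $d\to0$. For the same reason $\norm{U(t)}_\infty\le b-c$ on $[t_0,t_0+1]$. Since $\norm{\partial_tU(t_i)}\le Cd^{3/4}$ for $i=1,2$, the conserved momentum $\int\partial_tU\partial_xU$ vanishes.

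Next, $\int_t^{t+1}\norm{\partial_xU}^2\ge c$ for all $t$. Indeed, suppose that this integral is very small. We have $\norm U_\infty^2\le\norm U\norm{\partial_xU}$, and $U$ is uniformly $\frac12$-H\"older in time with values in $L^\infty$. So $|U|<a$ on $[t,t+1]$, and $U$ equals a free wave $h$ there. All frequencies of $h$ are at least $1$, so $\sup_\R\norm{\partial_xh}^2\le C\int_t^{t+1}\norm{\partial_xh}^2$. Then $|h|<a$ everywhere and $U=h$, which is absurd. With \eqref{eq:K} we get
\begin{equation}\label{eq:Klow}
\int_{t_1}^{t_2}\cK(U)\,dt\ge c+cd\,(t_2-t_1).
\end{equation}

Let $y_i$ be a maximum point of $|U(t_i)|$, for $i=1,2$. On each side of $y_i$ and within distance $R$ there is a point where $U^2\le C/R$. By \eqref{eq:bog}, the energy of $U(t_i)$ in $|x-y_i|>R$ is thus at most $C(d^{3/2}+1/R)$. Put $S=d^{-5/4}$. Since $V(U)\ge0$, energy travels at speed at most one. So the energy in $|x-y_i|>S+|t-t_i|$ is at most $Cd^{5/4}$, and $|U|\le a$ there by \eqref{eq:bog}. Likewise $|y_2-y_1|\le t_2-t_1+C$.

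Let $X$ be affine with $X(t_i)=y_i$, so that $|X'|\le2$. Put $R(t)=S+3\min(t-t_1,t_2-t)$. Then the energy in $|x-X(t)|>R(t)$ is at most $Cd^{5/4}$. Take a smooth $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and set
\[
M(t)=\int\chi\Big(\frac{x-X}{R}\Big)\,\partial_tU\,\Big((x-X)\partial_xU+\frac U2\Big)dx .
\]
The virial identity and the vanishing of the momentum give $M'=-\cK(U)+O(d^{5/4})$. The bound on the exterior energy gives $\int_{|x-y_i|\le2S}(x-y_i)^2(\partial_xU)^2\le CS$ at time $t_i$. Hence $|M(t_i)|\le Cd^{3/4}S^{1/2}=Cd^{1/8}$. For small $d$ this contradicts \eqref{eq:Klow}.

\smallskip\emph{Step 4: $b_+=\infty$.} We follow Payne and Sattinger \cite{PS}. Suppose that $U=U_+$ is bounded, hence global. By the invariance of $\cW$, $\norm{U(t)}_\infty\ge b$ for all $t$. Equality forces $\partial_tU(t)=0$, so the inequality is strict on a dense set of times.

At such a time, $s\mapsto H(sU,0)$ is at least $E$ at some $s<1$, and at most $E$ at $s=1$. Its derivative divided by $s$ is nonincreasing. So the derivative at $s=1$, which is $\norm U_{H^1}^2-\int Ug(U)$, is nonpositive. Hence $Y=\norm U^2$ satisfies $Y''\ge2\norm{\partial_tU}^2$. As $Y$ is bounded near $-\infty$, it increases to infinity. By \eqref{eq:conv},
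\[
Y''\ge(2+\gamma)\norm{\partial_tU}^2+(\gamma-2)Y-2\gamma E .
\]
So $YY''\ge2Y'^2$ for large $t$. Then $1/Y$ is positive, concave and strictly decreasing on a half-line, which is impossible.\qed

\section{The initial condition}\label{sec:gauss}

We fix $\kappa>0$ with $\max T_\e\le e^{\kappa/\e}$ for small $\e$, and numbers $\kappa'$ and $a_1>0$ with $\frac32\kappa<\kappa'<a_1^2<a^2$. We use Borell's isoperimetric inequality \cite{Bo} and the resulting concentration of Gaussian suprema.

\subsection{Approximation by waves of finite energy}

\begin{lemma}\label{lem:borell}
Let $B$ be a square of side $\rho^2$, and let $0<E'\le E$. Outside an event of probability at most $\exp(-E'/\e-\e^{-1/2})$, there is a free wave $h$ with
\[
H_0(h)\le E'+\sqrt\e,\qquad\sup_B|\phi-h|\le\e^{1/4}.
\]
\end{lemma}

\begin{proof}
A union bound over cells gives $\bP[\sup_B|\phi|>\e^{1/4}]\le C\rho^4e^{-c/\sqrt\e}\le\frac12$. By Borell's inequality, the sum of the set $\{\sup_B|\cdot|\le\e^{1/4}\}$ and of the Cameron--Martin ball of radius $R$ has probability at least $1-e^{-R^2/2}$. The squared Cameron--Martin norm is $2H_0/\e$, and we take $R^2=2(E'+\sqrt\e)/\e$.
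\end{proof}

\subsection{High cells}

A cell is \emph{high} if $|\phi|\ge a_1$ somewhere on it. Put $M=\lceil e^{\kappa'/\e}\rceil$.

\begin{lemma}\label{lem:sparse}
There is $m_0$ such that, for small $\e$, any given family of at most $M$ cells contains $m_0$ high cells with probability at most $e^{-4E/\e}$.
\end{lemma}

\begin{proof}
Choose $\kappa''\in(\kappa',a_1^2)$ and an integer $k$ with $k(\kappa''-\kappa')>4E$. If $k$ cells at mutual distance at least $R$ are high, then $\sum_i\pm\phi(z_i)\ge ka_1$ for some signs and some points $z_i$, one in each cell. By \eqref{eq:cov}, this sum has variance at most $\e(k/2+Ck^2R^{-1/2})$, and its supremum has mean $O(\sqrt\e)$. For a large fixed $R$, the probability is thus at most $e^{-k\kappa''/\e}$. There are at most $M^k$ choices of the cells. Finally, if $m_0$ is large, any $m_0$ cells include $k$ cells at mutual distance at least $R$.
\end{proof}

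\subsection{Decoupling}

The field $\phi$ has long range correlations, and we need a multiplicative decoupling of very rare events. For this we blur the field slightly. Given a square $\Omega$ of side $3\ell$, we sample $\phi$ on a grid of mesh comparable to $\rho^{-1/100}$. We add to each sample an independent centered Gaussian variable of variance $\e\rho^{-1/50}$, and interpolate linearly. The result is denoted by $\wt\phi_\Omega$; different squares receive independent noises. By \eqref{eq:cov},
\begin{equation}\label{eq:blur}
\bP\Big[\sup_\Omega|\wt\phi_\Omega-\phi|>\rho^{-1/400}\Big]\le\exp(-\rho^{1/400}).
\end{equation}

\begin{lemma}\label{lem:decouple}
Fix $k$. Let each of the events $B_1,\dots,B_k$ depend on $\wt\phi_\Omega$ for at most two squares $\Omega$. Suppose that squares attached to different events are at distance at least $\rho/2$. Then, uniformly,
\[
\bP[B_1\cap\dots\cap B_k]=(1+o(1))\prod_i\bP[B_i]+O(\exp(-\rho^{1/6})).
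\]
\end{lemma}

\begin{proof}
The samples form a Gaussian vector of dimension at most $\rho^{1/40}$. Let $\Sigma$ be its covariance, and $\Sigma_0$ the covariance obtained by making the $k$ groups independent. We have $\Sigma_0\ge\e\rho^{-1/50}$, and the entries of $\Sigma-\Sigma_0$ are $O(\e\rho^{-1/2})$. Hence $(1-\rho^{-2/5})\Sigma_0\le\Sigma\le(1+\rho^{-2/5})\Sigma_0$. The ratio of the two densities is therefore $1+o(1)$ on $\{x\cdot\Sigma_0^{-1}x\le\rho^{1/5}\}$. Under both laws, the complement has probability at most $\exp(-c\rho^{1/5})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:short}}

It suffices to bound the free evolution. The supremum over space and time of its $k$-th Fourier mode is at most $C\sqrt\e\,R_k/(1+k)$, where the $R_k$ are independent and have bounded second moments. Let $K=\exp(c/\sqrt\e)$ with $c$ small. By Chebyshev's inequality, with probability tending to one, the modes $k\le K$ contribute at most $C\sqrt\e\ln K<a/2$ at all times.

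The other modes form a stationary Gaussian field of variance $O(\e/K)$. Its supremum over a unit time interval has mean $O(\sqrt\e)$, and so exceeds $a/2$ with probability at most $e^{-2K}$. A union bound over $e^K$ intervals concludes.\qed

\section{The transition rate in a block}\label{sec:block}

\subsection{Description}

Let $\Omega=I\times[0,3\ell]$ with $|I|=3\ell$. Let $\Omega'$ and $\Omega''$ be the concentric squares of sides $2\ell$ and $3\ell/2$. In this section $u$ stands for $u[\phi,\Omega]$. Fix $a'\in(0,a)$ and $b'\in(b,\bar b]$. For a rectangle $\Delta\subset\Omega''$ we define
\[
A(\Delta;a',b')=\Big\{|\phi|<a'\text{ on }\Omega\setminus\Delta,\ \ \sup_\Omega|u|\ge b'\Big\}.
\]

\begin{proposition}\label{prop:block}
Uniformly in $\Delta$, we have $\bP[A(\Delta;a',b')]=\Gamma\,(|\Delta|+o(\ell^2))$.
\end{proposition}

We use the unnormalized Gibbs measure
\[
d\nu=e^{\Phi(\phi(\cdot,0))/\e}\,d\bP,\qquad\Phi(u)=\int_IF(u).
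\]
It satisfies $\bP\le\nu\le e^{C\ell/\e}\bP$.

\begin{lemma}\label{lem:inv}
The image of $\nu$ under $X_t=(u(t),\partial_tu(t))$ does not depend on $t\in[0,3\ell]$.
\end{lemma}

\begin{proof}
This is the classical invariance of the Gibbs measure (see \cite{MV}); we recall the argument in our setting. Replace $\Phi$ by $\Phi_\delta(u)=\Phi(\chi^\delta*u)$, where $\chi^\delta$ is a mollifier. Approximate the flow by alternating the free flow for a time $\tau$ and the map $(u,v)\mapsto(u,v+\tau\nabla\Phi_\delta(u))$. The first preserves the Gaussian measure. The second is, given $u$, a Cameron--Martin shift of $v$. As $\tau\to0$, the product of the Cameron--Martin factors converges to
\[
\exp\Big(-\frac1\e\int_0^t\bra{\nabla\Phi_\delta(u),\partial_su}\,ds\Big)=e^{-(\Phi_\delta(u(t))-\Phi_\delta(u(0)))/\e}.
\]
Let $\tau\to0$ and then $\delta\to0$. Fatou's lemma gives $\nu(f(X_t))\le\nu(f(X_0))$ for bounded continuous cylindrical $f\ge0$. The two measures have the same finite mass, so they are equal.
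\end{proof}

\subsection{The measure near a saddle}

For a sign $\sigma$ and $(y,t)\in\Omega'$, put $\xi=\sigma u(t)-Q_y$ and $v=\sigma\partial_tu(t)$. We define
\begin{gather*}
q=\bra{\xi,\psi_y},\qquad p=\bra{v,\psi_y},\qquad\alpha=\bra{\xi,\psi^0_y},\\
D=\sup_I|\xi|+\sum_{\chi\in\{\psi,\psi',\psi^0,(\psi^0)'\}}\big(|\bra{\xi,\chi_y}|+|\bra{v,\chi_y}|\big).
\end{gather*}
Thus $D$ measures the distance to the saddle, $q$ is the unstable coordinate and $\alpha$ the translation coordinate. From the equation,
\begin{equation}\label{eq:der}
\partial_y\alpha=\sqrt E+O(D),\quad \partial_t\alpha,\ \partial_yq,\ \partial_yp=O(D),\quad\partial_tq=p,\quad\partial_tp=\lambda^2q+O(D^2).
\end{equation}

Let $\cA_0=-\partial_{xx}+1$ and $\wt\cA=\cA+(1+\lambda^2)\psi\otimes\psi+\psi^0\otimes\psi^0$. Then $\wt\cA\ge c\cA_0$. Let $\wt\bP$ be the Gaussian law under which $\xi(\cdot+y)$ has covariance $\e\wt\cA^{-1}$, and $v$ is an independent white noise of intensity $\e$. Under $\wt\bP$, the variables $q,p,\alpha$ are independent with variance $\e$. Its covariance is dominated by a multiple of the thermal one, so $\wt\bE\,e^{c_1D^2/\e}\le C\ell$ for some $c_1>0$.

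\begin{lemma}\label{lem:dens}
Fix $(\sigma,y,t)$. On $\{D\le a/2\}$, the image of $\nu$ under $(\xi,v)$ is
\begin{equation}\label{eq:dens}
\frac{\sqrt2\,\lambda c_Q}{\sqrt E}\;e^{-E/\e}\exp\Big(\frac{(1+\lambda^2)q^2+\alpha^2+O(D^3)}{2\e}\Big)\,d\wt\bP .
\end{equation}
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:inv}, the Cameron--Martin formula and $\cA_0Q=g(Q)$. They show that the density with respect to the thermal law is
\[
e^{-E/\e}\exp\Big(\frac1\e\int_I\big[F(Q_y+\xi)-F(Q_y)-g(Q_y)\xi\big]\Big).
\]
The integrand vanishes outside the bounded set $\{Q_y\ge a/2\}$, and equals $\frac12g'(Q_y)\xi^2+O(D^3)$. This gives \eqref{eq:dens} with the constant $\det(\wt\cA\cA_0^{-1})^{-1/2}$.

To evaluate it, let $f_\pm$ solve $(\cA+s)f=0$ with $f_\pm=e^{\mp\sqrt{1+s}\,x}$ near $\pm\infty$. The Jost--Pais formula (see \cite{Si}) reads
\[
\det\big((\cA+s)(\cA_0+s)^{-1}\big)=\frac{f_+f_-'-f_+'f_-}{2\sqrt{1+s}} .
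\]
At $s=0$ we have $f_\pm=\mp Q'/c_Q$. The Wronskian vanishes there and has derivative $\int f_+f_-$. So the derivative of the determinant at $0$ is $\mathrm{Det}'=-E/(2c_Q^2)$. Passing from $\cA$ to $\wt\cA$ multiplies the determinant by $(1+s)^2/(s(s-\lambda^2))$. Hence $\det(\wt\cA\cA_0^{-1})=E/(2c_Q^2\lambda^2)$.
\end{proof}

The thermal field has infinite energy. The next lemma replaces the coercivity that energy conservation would provide. Put $r_0=\sqrt\e\,|\ln\e|$.

\begin{lemma}\label{lem:coer}
For a small $d_0>0$ and a large $C_0$ there is an event $\cG$, with $\nu(\cG^c)=O(\e^k\Gamma)$ for every $k$, on which the following holds. First, $|u(x,t)|\le2\e^{-1}(1+\dist(x,I))$ for $0\le t\le3\ell$. Second, for all $\sigma$ and all $(y,t)\in\Omega'$,
\begin{equation}\label{eq:coer}
D\le d_0\quad\Longrightarrow\quad D\le C_0(|q|+|\alpha|+r_0).
\end{equation}
\end{lemma}

\begin{proof}
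Fix $(\sigma,y,t)$ and consider the event $\frac12C_0(|q|+|\alpha|+r_0)<D\le2d_0$. If $d_0$ is small and $C_0$ large, the last exponent in \eqref{eq:dens} is at most $(c_1D^2-r_0^2)/\e$ on this event. Its $\nu$-measure is thus at most $C\ell\exp(-E/\e-|\ln\e|^2)$. We exclude it at all points of a grid of mesh $\e^9$.

We also require that $|\phi|\le\e^{-1}(1+\dist(x,I))$ for $0\le t\le3\ell$, and that $\phi$ be $\frac13$-H\"older on $\Omega$ with constant $\e^{-1}$. This fails with $\bP$-probability at most $\exp(-\e^{-2})$, which is negligible for $\nu$ as well. The function $u-\phi$ is bounded and Lipschitz, with constants polynomial in $\ell$. For an exponentially decaying $\chi\in C^2$, the equation bounds the second time derivative of $\bra{u,\chi_y}$, and hence the first. So $q$, $\alpha$ and $D$ are $\frac13$-H\"older in $(y,t)$ with constant $\e^{-2}$. They vary by $O(\e)$ between grid points, and \eqref{eq:coer} follows.
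\end{proof}

\subsection{The motion near a saddle}

We work on $\cG$. At a given time there is at most one $(\sigma,y)$ with $\alpha=0$ and $D\le d_0$. Indeed, the bound $\sup_I|\xi|\le d_0$ determines $\sigma$, and determines $y$ up to $O(d_0)$; in that range $\partial_y\alpha>0$. Put
\[
r=p/\lambda+q,\qquad s=p/\lambda-q,\qquad m=\max(|r|,|s|),\qquad r_1=\e^{5/8}.
\]
Fix a small $d_1$ with $3C_0d_1<d_0$. By continuity, the bound in \eqref{eq:coer} persists along any path in $(y,t)$ on which $|q|+|\alpha|\le2d_1$.

From a point with $\alpha=0$, $D\le d_0$ and $m<d_1$, we can therefore follow the curve $\alpha(y(t),t)=0$ as long as $m\le d_1$. We call this curve a \emph{track}. Along it, \eqref{eq:der} gives
\begin{equation}\label{eq:ode}
D+|\dot y|\le C(m+r_0),\qquad|\dot r-\lambda r|+|\dot s+\lambda s|\le C(m+r_0)^2 .
\end{equation}
The last bound is at most $\lambda m/100$ when $r_1/8\le m\le d_1$. In this range we deduce two facts.
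\begin{itemize}
\item[(T1)] The cones $|r|\ge|s|/2$, $|r|\ge|s|$ and $|r|\ge2|s|$ are forward invariant. In each, $r$ keeps its sign and $|r|$ grows at exponential rate at least $\lambda/2$. A track in the second cone enters the third after a bounded time.
\item[(T2)] While $|r|\le|s|$, the quantity $|s|$ decreases at exponential rate at least $\lambda/2$.
\end{itemize}

A \emph{crossing} is a point with $\alpha=q=0$, $p>0$ and $D\le d_0$. Let $\cS$ be the event that some track stalls, that is, has $m\le r_1$ at a point of $(\Omega'')^{\Lambda}$.

\begin{lemma}\label{lem:stall}
We have $\nu(\cS\cap\cG)=O(\e^{1/4}\ell^2\Gamma)$.
\end{lemma}

\begin{proof}
By \eqref{eq:ode}, a stalling track has $m\le Cr_1$ during a unit time. Moving $y$ by at most $c\sqrt\e$ changes $q$ and $p$ by $O(r_0\sqrt\e)=o(r_1)$. So the conditions $|q|+|p|\le Cr_1$, $|\alpha|\le\sqrt\e$ and $D\le2C_0r_0$ hold on a set of points $(y,t)$ of area at least $c\sqrt\e$. At a fixed point they have $\nu$-measure at most $Cr_1^2\e^{-1}e^{-E/\e}$, by \eqref{eq:dens}. Markov's inequality concludes.
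\end{proof}

Put $H_I=H_0-\Phi$. A \emph{splitting} is a decomposition $u=w+\zeta$ on $\Omega$ with three properties: $\sup_\Omega|\zeta|\le\e^{1/4}$; $w$ is a finite energy solution of $(\partial_{tt}-\partial_{xx}+1)w=\one_Ig(u)$; and $H_I(w(t))\le E+o(1)$ at some time $t$. Since
\[
\frac d{dt}H_I(w)=\int_I(g(u)-g(w))\,\partial_tw=O(\e^{1/4}\ell^2),
\]
the last bound then holds for all $t\in[0,3\ell]$.

\begin{lemma}\label{lem:exit}
Consider configurations in $\cG$ which have a splitting. Suppose that a track satisfies $r_1/4\le|r|=|s|=o(1)$ at a point $z_*=(y_*,t_*)\in(\Omega'')^\Lambda$. Put $B=B(z_*,\Lambda_0)$.
\begin{enumerate}
\item[(i)] If $r>0$, then $\sup_I|u(t_+)|>\bar b$ at some time $t_+>t_*$. Between $t_*$ and $t_+$ the nonlinear set lies in $B$.
\item[(ii)] If $r<0$, then after $t_*$ we have $|u|\le b+o(1)$ on $\Omega$, and the nonlinear set lies in $B$. After $t_*+\Lambda_0$, the function $w$ equals a free wave which is $o(1)$ uniformly on $\R^2\setminus B$.
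\end{enumerate}
The same statements hold backward in time, with $-s$ in place of $r$.
\end{lemma}

\begin{proof}
By (T1), the track reaches $|r|=d_1$ after a time which diverges and is $O(|\ln\e|)$. We move this exit point to the origin and take $\sigma=+1$. By \eqref{eq:ode},
\begin{equation}\label{eq:decay}
D+|y(t)|\le Ce^{\lambda t/2}+o(1),\qquad t_*\le t\le0 .
\end{equation}
On $I$, the function $F(w(0))$ vanishes outside $\{Q\ge a/2\}$. So the Cauchy data of $w$ at time $0$ are bounded in $\cH$. Along a subsequence they converge weakly to the data of a solution $U$ of \eqref{eq:nlw}, and $\Phi(w(0))\to\int F(U(0))$. Thus $H(U)\le E$.

By Gronwall's lemma in light cones, $u\to U$ locally uniformly. The coordinates $q$ and $\alpha$ converge too, since the contribution of $\R\setminus I$ is negligible on $\cG$. So does $p=\partial_tq$, because $\partial_tp$ is bounded on bounded time intervals.

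By \eqref{eq:decay}, $\xi=U-Q$ satisfies $\norm{\xi(t)}_\infty\le Ce^{\lambda t/2}$ for $t\le0$. The identity
\begin{equation}\label{eq:id}
H(U)-E=H_0(\xi,\partial_t\xi)-\int\big[F(Q+\xi)-F(Q)-g(Q)\xi\big]
\end{equation}
then gives $H_0(\xi,\partial_t\xi)\le Ce^{\lambda t}$ as $t\to-\infty$. Moreover $U\ne Q$, since $m=d_1$ at time $0$. So $U$ is a time translate of $U_+$ or $U_-$. By (T1), $|r|\ge2|s|$ at each fixed negative time, so $q$ has the sign of $r$. Hence $U$ is a translate of $U_{\sgn r}$.

In particular $H(U)=E$, and the convergence of the Cauchy data is strong. By the energy inequality, $w\to U$ in $\cH$, uniformly on bounded time intervals. As $U_+$ exceeds $\bar b$, this and \eqref{eq:decay} prove (i).

In case (ii), Assumptions \ref{hyp:disp} give $R$ such that $U$ equals a free wave $h_-$ for $t\ge R$, with $|h_-|\le a/2$ there. The free wave with the Cauchy data of $w$ at time $R$ is within $o(1)$ of $h_-$, uniformly on $\R^2$. By uniqueness it equals $w$ for $t\ge R$. This proves the claims on $w$ and on the nonlinear set. The bound $|u|\le b+o(1)$ follows from \eqref{eq:decay} for very negative $t$, and from $|U_-|<b$ for the remaining times.

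Time reversal preserves the equation and \eqref{eq:coer}, and changes $(r,s)$ into $(-s,-r)$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:pass}
Consider configurations in $\cG\setminus\cS$ with $\sup_\Omega|\phi-h_\e|\le\e^{1/4}$. Suppose that the free waves $h_\e$ satisfy case {\rm(b)} of Lemma \ref{lem:dich} at points $z_\e\in\Omega''$. For small $\e$, one of the following holds.
\begin{enumerate}
\item[(i)] There is a crossing with $p\ge\lambda r_1$ in $B(z_\e,\Lambda_0)$, and $\sup_I|u(t_+)|>\bar b$ at some time $t_+$. Up to $t_+$ the nonlinear set lies in $B(z_\e,2\Lambda_0)$.
\item[(ii)] We have $\sup_\Omega|u|\le b+o(1)$, and the whole nonlinear set lies in $B(z_\e,2\Lambda_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $w=h_\e+G*(\one_\Omega\,g(u))$ gives a splitting, since $H_I\le H_0$. We move $z_\e$ to the origin. For a large fixed $R$ there is no source before time $-R$. Hence $w\to U$ in $\cH$ on bounded time intervals, where $U$ is the solution in Lemma \ref{lem:dich}(b).

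By Lemma \ref{lem:well}, from some time $t_0$ on, $U$ has a track with $D\le d_0/2$, $m\le d_1/2$ and $D\to0$. It is the locally uniform limit of a track of $u$. So it satisfies \eqref{eq:coer} and \eqref{eq:ode} with $r_0=0$. Also $m>0$, because $U$ is not a saddle. Since $m\to0$, (T1) forces $|r|<|s|/2$ for all $t\ge t_0$. By (T2) and \eqref{eq:id}, $U$ converges exponentially fast to a saddle. As $|U|<b$, its time reversal is $U_-$ up to symmetries. Hence $q<0$ and $s>0$ on its track.

The track of $u$ thus has $s>|r|$ on any fixed interval $[t_0,t_1]$, for small $\e$. By (T2), $s$ keeps decreasing exponentially while $s>|r|$. Since the track does not stall, there is a time $t_*=O(|\ln\e|)$ at which $r_1\le|r|=s=o(1)$. Up to $t_*$, the nonlinear set has bounded width, and $|u|\le b+o(1)$ as in the previous proof. We now apply Lemma \ref{lem:exit}. If $r>0$, the point reached at $t_*$ is a crossing with $p=\lambda r$.
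\end{proof}

\subsection{Proof of Proposition \ref{prop:block}}

We count crossings by integrating the density
\[
n(\sigma,y,t)=\frac{\sqrt E\,p}{4\e^2}\;\one\{|q|\le\e,\ |\alpha|\le\e,\ p\ge\lambda r_1/2,\ D\le2C_0r_0\}.
\]
Integrals of $n$ are taken in $(y,t)$ and summed over $\sigma$. Note that $r_0^3=o(\e)$, and that $\wt\bP[D>2C_0r_0]$ is smaller than any power of $\e$. So \eqref{eq:dens} gives, at each $(\sigma,y,t)$,
\begin{equation}\label{eq:flux}
\nu(n)=(1+o(1))\,\sqrt2\,\lambda c_Q\,e^{-E/\e}\,\frac1{2\pi\e}\sqrt{\frac\e{2\pi}}=(1+o(1))\,\frac\Gamma2 .
\end{equation}

On $\cG$, near a point where $n>0$, we can use $(\alpha,t)$ as coordinates. By \eqref{eq:der}, $dy\,dt=(1+o(1))E^{-1/2}d\alpha\,dt$. At fixed $\alpha$ we have $\dot q=p+O(r_0^2)$ and $\dot p=O(|q|+r_0^2)$, where $r_0^2=o(r_1)$. Hence the point lies in a \emph{patch} of diameter $o(1)$ which $(\alpha,q)$ maps diffeomorphically onto $[-\e,\e]^2$. On this patch $p$ is constant up to a factor $1+o(1)$. The patch contains exactly one crossing, and the integral of $n$ over it is at most $1+o(1)$. In the same way, a crossing with $p\ge\lambda r_1$ has a patch on which this integral equals $1+o(1)$.

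\subsubsection{Upper bound}
By Lemmas \ref{lem:borell}, \ref{lem:coer} and \ref{lem:stall}, at a cost $o(\ell^2\Gamma)$ we may restrict to configurations in $\cG\setminus\cS$ which satisfy the conclusion of Lemma \ref{lem:borell} on $\Omega$, with $E'=E$. On $A(\Delta;a',b')$ we apply Lemma \ref{lem:dich} with $N=\Omega$. Since $\sup_\Omega|u|\ge b'$, case (b) holds, and then case (i) of Lemma \ref{lem:pass}. So $\int_{\Delta^\Lambda}n\ge1-o(1)$. Using $\bP\le\nu$ and \eqref{eq:flux}, we obtain
\[
\bP[A(\Delta;a',b')]\le(1+o(1))\,\Gamma|\Delta^\Lambda|+o(\ell^2\Gamma)=\Gamma(|\Delta|+o(\ell^2)).
\]

\subsubsection{Lower bound}
Given $(\sigma,y,t)$, let $\zeta$ be the free wave with Cauchy data $\sigma(\xi,v)$ at time $t$. Put $n'=n\,\one\{\sup_\Omega|\zeta|\le\e^{1/4}\}$. The new condition fails with $\wt\bP$-probability at most $C\ell^2e^{-c/\sqrt\e}$, so \eqref{eq:flux} holds for $n'$ too. Let $\Delta_-$ be the set of points at distance more than $\Lambda$ from the complement of $\Delta$. Since $n'\le\e^{-2}$,
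\begin{equation}\label{eq:low}
\nu\Big(\one_\cG\int_{\Delta_-}n'\Big)=\Gamma(|\Delta|+o(\ell^2)).
\end{equation}

Consider a configuration in $\cG$ with $n'>0$ at a point of $\Delta_-$. The function $w=u-\zeta$ has Cauchy data $(\sigma Q_y,0)$ at time $t$, so it gives a splitting. At the crossing of the corresponding patch we have $r_1/4\le r=s=o(1)$. Forward in time, Lemma \ref{lem:exit}(i) shows that $|u|$ exceeds $\bar b$. Backward in time, Lemma \ref{lem:exit}(ii) shows that $\phi-\zeta$ is $o(1)$ outside $\Delta$. Thus the configuration belongs to $A(\Delta;a',b')$. On this event $|\phi(\cdot,0)|<a$ on $I$, so $\nu=\bP$ there.

Finally, $n'$ is nonzero on at most one patch meeting $\Delta_-$. Indeed, take two such patches. Up to the later crossing we have $|u|\le b+o(1)$. After the earlier crossing, its track has $q>0$ until it exits, so no other crossing occurs meanwhile. At the exit $u$ is following $U_+$, so $|u|$ has already exceeded $b$ by a fixed amount. This is a contradiction.

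Hence $\int_{\Delta_-}n'\le1+o(1)$ on $\cG$. The left side of \eqref{eq:low} is then at most $(1+o(1))\bP[A(\Delta;a',b')]$.\qed

\section{Estimates in the whole domain}\label{sec:global}

\subsection{Description}

We return to $u=u[\phi,\Pi]$ and write $\cD=\cD_\e$, $J=J_\e$. We tile the plane by half-open squares $\Delta_j$ of side $\ell$, called blocks. Let $\Omega_j$ be the concentric square of side $3\ell$. Since $\phi$ is stationary, Section \ref{sec:block} applies to each $u[\phi,\Omega_j]$. It provides events $\cG_j$, $\cS_j$ and $A_j=A(\Delta_j;a_1,\bar b)$.

Let $\mathcal J$ index the blocks contained in $\cD$. At most $C(|J|+1)$ blocks meet $\partial\cD$, so $|\mathcal J|\,\ell^2\Gamma\to\theta$. Fix $E_1\in(0,E)$ with $\limsup\e\ln|J|<E_1$, and put $T=e^{\kappa/\e}$.

\begin{lemma}\label{lem:good}
With probability tending to one, the following hold.
\begin{enumerate}
\item Consider the squares of side $\rho^2$ centered at the integer points of $\cD^{\rho^2}$. Each meets fewer than $m_0$ high cells, and satisfies the conclusion of Lemma \ref{lem:borell} with $E'=E$. Those centered in $(\partial\cD)^{\rho^2}$ satisfy it with $E'=E_1$.
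\item For each block $\Delta_j$ meeting $\cD$, the event $\cG_j\setminus\cS_j$ occurs. For each edge $\Sigma$ of such a block, $A(\Sigma^\Lambda;a_1,\bar b)$ does not occur.
\item For every $z\in\cD$,
\begin{equation}\label{eq:far}
\norm g_\infty\sum_{\substack{\mathsf c\ \mathrm{high}\\ \dist(\mathsf c,z)\ge\rho/3}}\ \int_{\mathsf c^\Lambda\cap\Pi}|G(z-z')|\,dz'\le\rho^{-1/5}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $C\rho^4e^{E/\e}$ squares in (1), and at most $C\rho^4e^{E_1/\e}$ of them near the boundary. So (1) follows from Lemmas \ref{lem:borell} and \ref{lem:sparse}. In (2), each block fails with probability $o(\ell^2\Gamma)$, by Lemmas \ref{lem:coer} and \ref{lem:stall} and Proposition \ref{prop:block}.

For (3), only cells within distance $2T$ of $z$ contribute. Let $z_0$ be an integer point nearest to $z$. List the cells at distance between $\rho/4$ and $3T$ from $z_0$ in decreasing order of $\bar G(z_0-\cdot)$, evaluated at their centers. Cut this list into consecutive groups of $M$ cells. Over all $z_0$ there are at most $e^{3E/\e}$ groups. So by Lemma \ref{lem:sparse}, with probability tending to one, each has fewer than $m_0$ high cells.

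The maximum of $\bar G$ on a group is at most its mean on the preceding group. The sum of $\bar G$ over the whole list is $O(T^{3/2})$. By \eqref{eq:G}, the left side of \eqref{eq:far} is therefore at most
\[
Cm_0\Lambda^3\big(\rho^{-1/4}+T^{3/2}/M\big).
\]
This is less than $\rho^{-1/5}$, because $\kappa'>3\kappa/2$.
\end{proof}

\subsection{Reduction to the blocks}

\begin{proposition}\label{prop:red}
For small $\e$, on the event of Lemma \ref{lem:good}, we have $\sup_\cD|u|\ge b_*$ if and only if $A_j$ occurs for some $j\in\mathcal J$.
\end{proposition}

\begin{proof}
Join two high cells when their distance is at most $\rho$. Let $Z_i$ be the resulting clusters which meet $\cD^\Lambda$. Each has fewer than $m_0$ cells. Put $N_i=Z_i^\Lambda\cap\Pi$ and $u_i=u[\phi,N_i]$.

\smallskip\emph{Step 1: a single cluster.} We claim that each cluster is of one of two kinds.
\begin{itemize}
\item \emph{Harmless}: $\sup_{N_i}|u_i|\le(b+b_*)/2$, and the nonlinear set of $u_i$ lies in $Z_i^{2\Lambda_0}$.
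\item \emph{Active}: $N_i\subset\cD$, and $|u_i|>\bar b$ at a point of $N_i$ with time coordinate $t_i$. Up to time $t_i$, the nonlinear set lies in $Z_i^{2\Lambda_0}$.
\end{itemize}
We apply Lemma \ref{lem:dich} to $N_i$, with $a'=a_1$ and the free wave given by Lemma \ref{lem:good}(1). In case (a) the cluster is harmless. Case (b) cannot occur near $\partial\cD$, since $E_1<E$. So in case (b) the point $z_\e$ lies in a block $\Delta_j$ deep inside $\cD$. In the square of side $\rho^2$, the field $\phi$ is then $o(1)$ outside $B(z_\e,\Lambda_0)$. Hence $B(z_\e,2\Lambda_0)\subset N_i\subset\Omega_j$.

By Lemma \ref{lem:pass} and uniqueness, $u_i=u[\phi,\Omega_j]$. This holds up to $t_+$ in case (i) of that lemma, and at all times in case (ii). The cluster is active in the first case and harmless in the second.

For an active cluster, either $A_j$ occurs, or $A(\Sigma^\Lambda;a_1,\bar b)$ occurs for an edge $\Sigma$ of $\Delta_j$. The latter is excluded. Conversely, suppose that $A_j$ occurs with $j\in\mathcal J$. Lemma \ref{lem:dich}, applied to $\Omega_j$ with time counted from its bottom, must give case (b). Lemma \ref{lem:pass} must then give case (i). As above, the cluster of $z_\e$ is active. So an active cluster exists if and only if $A_j$ occurs for some $j\in\mathcal J$.

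\smallskip\emph{Step 2: all clusters together.} Let $t_{\min}$ be the smallest of the times $t_i$, with $t_{\min}=\infty$ if no cluster is active. The set $\cD'=\cD\cap\{t\le t_{\min}\}$ contains the past in $\Pi$ of each of its points. Put $\wh u=u[\phi,\bigcup_iN_i]$. By \eqref{eq:far}, the other clusters contribute at most $\rho^{-1/5}$ to $\wh u$ on $N_i\cap\cD$. So \eqref{eq:lip}, applied to $N_i\cap\cD$, gives
\begin{equation}\label{eq:close}
\sup_{N_i\cap\cD}|\wh u-u_i|\le e^{Cm_0\Lambda^2}\rho^{-1/5}\le\rho^{-1/6}.
\end{equation}

Let $z\in\cD'\setminus\bigcup_iN_i$. Then $|\phi(z)|<a_1$. At most one cluster is within distance $\rho/3$ of $z$. By Step 1, \eqref{eq:G} and \eqref{eq:close}, its contribution to $\wh u(z)$ is
\[
O(\Lambda_0^3\Lambda^{-1/4}+\Lambda^2\rho^{-1/6})=o(1).
\]
The other clusters contribute at most $\rho^{-1/5}$. Thus $|\wh u(z)|<a$, and $g(\wh u(z))=0$. So $\wh u$ solves the full equation on $\cD'$, and $\wh u=u$ there.

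If no cluster is active, then $\cD'=\cD$, and \eqref{eq:close} gives $\sup_\cD|u|<b_*$. Otherwise \eqref{eq:close} gives $|u|\ge\bar b-\rho^{-1/6}>b_*$ at a point of $\cD$ with time coordinate $t_{\min}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

By Proposition \ref{prop:red}, we must show that the probability that no $A_j$ with $j\in\mathcal J$ occurs tends to $e^{-\theta}$. For $\theta=0$ this follows from Proposition \ref{prop:block} and a union bound. Assume $\theta>0$.

Fix $a_1<a_2<a_3<a$ and $b_1\in(b,b_*)$. Put $A_j^+=A(\Delta_j;a_3,b_1)$. Let $\wt A_j$ be the event $A(\Delta_j;a_2,b_*)$ with $\wt\phi_{\Omega_j}$ in place of $\phi$. By \eqref{eq:blur} and \eqref{eq:lip}, we have $A_j\subset\wt A_j\subset A_j^+$ outside an event of probability at most $\exp(-\rho^{1/400})$. The asymptotics in Proposition \ref{prop:block} do not depend on the two levels. Therefore
\begin{equation}\label{eq:tilde}
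\bP[\wt A_j]=(1+o(1))\,\ell^2\Gamma,\qquad\sum_{j\in\mathcal J}\bP[A_j\,\triangle\,\wt A_j]\to0 .
\end{equation}

Write $i\sim j$ if $i\ne j$ and $\dist(\Delta_i,\Delta_j)\le\rho$. The event $A_j^+$ forces $|\phi|\ge a$ somewhere in $\Delta_j$. So $A_i^+\cap A_j^+$ is empty for adjacent blocks. For other pairs $i\sim j$, it is incompatible with the conclusion of Lemma \ref{lem:borell} around $\Delta_j$, with $E'=E$. Indeed, $A_j^+$ then forces case (b) of Lemma \ref{lem:dich}, so that $\phi=o(1)$ on $\Delta_i$. Hence
\begin{equation}\label{eq:pairs}
\sum_{j\in\mathcal J}\sum_{i\sim j}\bP[\wt A_i\cap\wt A_j]\le C|\mathcal J|\,\rho^2\exp(-E/\e-\e^{-1/2})\to0 .
\end{equation}

Let $X$ be the number of $j\in\mathcal J$ such that $\wt A_j$ occurs and no $\wt A_i$ with $i\sim j$ occurs. Let $S_k(R)$ be the number of ordered $k$-tuples of blocks in $\mathcal J$, at mutual distance more than $R$, whose events $\wt A_j$ all occur. By Lemma \ref{lem:decouple} and \eqref{eq:tilde}, both $\bE S_k(\rho)$ and $\bE S_k(3\rho)$ tend to $\theta^k$. Moreover
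\[
S_k(3\rho)-S_k'\le X(X-1)\cdots(X-k+1)\le S_k(\rho).
\]
Here $S_k'$ counts the tuples in $S_k(3\rho)$ with a member $j$ such that $\wt A_i$ occurs for some $i\sim j$. We apply Lemma \ref{lem:decouple} again, treating $\wt A_i\cap\wt A_j$ as one event. With \eqref{eq:pairs}, this gives $\bE S_k'\to0$.

So all factorial moments of $X$ converge to those of a Poisson variable of mean $\theta$, and $\bP[X=0]\to e^{-\theta}$. By \eqref{eq:tilde} and \eqref{eq:pairs}, with probability tending to one, $X$ is the number of $j\in\mathcal J$ for which $A_j$ occurs. This proves the theorem.\qed

\begin{proof}[Proof of Corollaries \ref{cor:exp} and \ref{cor:kjm}]
The event $\tau_\e([0,L])>t$ means that $|u|<b_*$ on a trapezoid of height $t$, base $L+2t$ and area $Lt+t^2$. For $t=\theta/(\Gamma L_\e)$ with $\theta>0$, we have $\e\ln t\to\kappa$ and $\Gamma t^2\to0$. Theorem \ref{th:main} gives Corollary \ref{cor:exp}.

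For Corollary \ref{cor:kjm}, apply the theorem to a finite union of backward light cones of size $\Gamma^{-1/2}$. Its hypotheses hold because $E/2<2a^2/3$. The segments of the initial line between the cones do not matter, since $\Gamma^{-1/2}e^{-b^2/\e}$ is exponentially small. This gives the convergence of the finite dimensional distributions. The processes are $1$-Lipschitz in $x$, so they are tight.
\end{proof}

\end{document}
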